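# On the growth exponent of loop-erased random walk in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider loop-erased random walk on $\mathbb Z^3$. The expected number of steps it takes to reach distance $n$ is of order $n^\beta$, and a 1988 theorem of Lawler gives $\beta\le 5/3$, the Flory value. We prove that $\beta<5/3$. The main step concerns the conditional probability that an independent random walk avoids the loop-erased walk: for every $q>1$, its $q$-th moment exceeds the $q$-th power of its mean by a power of $n$. It follows that the scaling limit has Hausdorff dimension less than $5/3$, and that the uniform spanning tree of $\mathbb Z^3$ has spectral dimension greater than $9/7$.

## 1 Introduction

This paper is about the length of loop-erased random walk (LERW) in three dimensions. The model, introduced by G. Lawler [8], is the self-avoiding path obtained from simple random walk by deleting loops as they form. Write $M_n$ for the number of steps in the loop-erasure of a walk run from the origin to distance $n$.

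In other dimensions the growth of $M_n$ is understood. The exponent is $2$ for $d\ge5$ [8], and also for $d=4$, with a logarithmic correction [11, 15]. For $d=2$, R. Kenyon [6] showed that it is $5/4$.

In three dimensions no exact value is known. G. Kozma [7] constructed the scaling limit, D. Shiraishi [19] proved that a growth exponent $\beta$ exists, and X. Li and Shiraishi [16] obtained $\mathbf EM_n\asymp n^\beta$. Lawler's estimates [9, 13] give
$$1<\beta\le 5/3 .$$
As far as we know, the upper bound has not been improved since [9]. It is still the source of the exponent $5/6$ quoted for distances in the random walk trace in the recent paper [5].

The number $5/3$ arises as follows. Let $X_n$ be the conditional probability, given the LERW, that an independent walk from the origin reaches distance $n$ without meeting it. Then $\mathbf EM_n\asymp n^2\,\mathbf EX_n$. The first moment of $X_n$ cannot be computed directly, but Lawler observed that the third can be controlled by counting first intersections of two paths. Hölder's inequality then gives
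$$\mathbf EX_n\le(\mathbf EX_n^3)^{1/3}\le Cn^{-1/3}.\tag{1}$$
In four dimensions the corresponding use of Hölder's inequality loses only a constant [15]. This leaves the following.

**Question.** Is the bound $\beta\le5/3$ sharp?

Our main result, Theorem 1, says that it is not.

**Theorem.** *There are $\delta>0$ and $C<\infty$ such that $\mathbf EM_n\le Cn^{5/3-\delta}$ for all $n\ge1$.*

We do not compute $\delta$, and the value the proof gives would be very small.

### 1.1 Predictions and earlier work

The reciprocal $3/5$ of Lawler's bound is Flory's prediction for the displacement exponent of self-avoiding walk. Simulations, beginning with those of A. Guttmann and R. Bursill [4], have long indicated that LERW has a different exponent. D. Wilson's estimate [22] is $\beta=1.62400\pm0.00005$.

The closest rigorous result is Lawler's theorem [12] that Brownian intersection exponents are strictly concave. It also makes a Hölder bound strict by exploiting fluctuations on each scale. It concerns the Brownian trace, however, and gives no improvement of (1) for the loop-erasure.

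### 1.2 Outline of the proof

The strategy comes from the work of M. Damron, J. Hanson and P. Sosoe [2] on critical planar percolation. They showed that the shortest crossing of a box is much shorter than the lowest one (see [3] for a power bound). In each annulus around a typical point, they force a very unusual geometry, a detour confined to a thin region, which changes a length by a factor $\epsilon$. This event has small probability, but the probability does not decay with the scale. Moreover, $\epsilon$ can be chosen after all the gluing constants have been fixed.

We use the same scheme, with the thin detour replaced by a *cage*: a piece of the LERW that fills a spherical shell so densely that an independent walk crosses the shell with probability at most $\epsilon$. We reveal the LERW from the origin outward and follow the conditional expectation of $X_n$. A cage should cut this martingale in half. If that can happen on every scale, then $X_n$ is far from its mean and (1) is wasteful.

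There are three difficulties.

1. A curve in three dimensions can be dense and still be nearly invisible to random walk. We need each small piece of the cage to have capacity comparable to its diameter, and to survive later erasures. Section 5 obtains this from an intersection argument of R. Lyons, Y. Peres and O. Schramm [17]. Constructions that steer LERW through a chain of boxes appear in [1, 21].

2. The loss caused by a cage might be recovered on larger scales. Quasi-independence of the two ends of LERW limits the recovery to a constant factor, and we choose $\epsilon$ to beat that constant.

3. We have no lower bound on the martingale that holds for every initial segment. Comparing means shows that a suitable bound holds on an event carrying half of its mass. This is enough, because relative entropy adds over scales.

## 2 Notation and results

Paths are nearest-neighbor paths in $\mathbb Z^3$, identified with their vertex sets when we take intersections. Concatenation is written $\oplus$. The loop-erasure $\mathrm{LE}(\lambda)$ is built one step at a time. If $\lambda$ moves to a vertex of the current erasure, the erasure is cut back to that vertex; otherwise the vertex is appended. Thus $\mathrm{LE}(\lambda)$ is a subsequence of $\lambda$, and the following holds.

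**(LE)** If $L=\mathrm{LE}(\lambda)$ and a continuation $\lambda'$ avoids $L[0,u-1]$, then $L[0,u]$ is an initial segment of $\mathrm{LE}(\lambda\oplus\lambda')$.

Let $\mathbb B(z,a)$ be the open Euclidean ball, and put $B(z,a)=\mathbb B(z,a)\cap\mathbb Z^3$ and $B(a)=B(0,a)$. We write $S$ for simple random walk, $\tau_D$ for its exit time from $D$, and $\tau_a=\tau_{B(a)}$. Constants $c,C$ are positive and absolute unless a dependence is stated, and $\asymp$ means comparable up to such constants.

### 2.1 Escape probabilities

For $S$ started at $0$, let $\gamma_D=\mathrm{LE}(S[0,\tau_D])$. Put $\gamma_n=\gamma_{B(n)}$ and $\gamma_\infty=\gamma_{\mathbb Z^3}$, so that $M_n$ is the number of steps of $\gamma_n$.

For a path $\gamma$ from $0$, let $\gamma|_r$ be its initial segment up to the first vertex outside $B(r)$. Let $\gamma|^m$ be the final segment that follows its last visit to $B(m)$. With $S'$ an independent walk from $0$, having exit times $\tau'_r$, set
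$$\mathrm{esc}_r(\gamma)=\mathbf P\big(S'[1,\tau'_r]\cap\gamma|_r=\emptyset\ \big|\ \gamma\big),\qquad X_{n,r}=\mathrm{esc}_r(\gamma_n),\qquad X_n=X_{n,n}.$$
The variable $X_{n,r}$ is non-increasing in $r$. Define also
$$\mathrm{Es}(n)=\mathbf EX_n,\qquad \mathrm{Es}^\infty(n)=\mathbf E\,\mathrm{esc}_n(\gamma_\infty),\qquad \mathrm{Es}(m,n)=\mathbf P\big(S'[0,\tau'_n]\cap\gamma_n|^m=\emptyset\big).$$

We use two published results.

**Theorem** (Shiraishi [19, Section 6.2]; Li and Shiraishi [16, Corollary 1.3]). *There is $\alpha\in[1/3,1)$ such that, for $1\le m\le n/2$,*
$$\mathrm{Es}(n)\asymp\mathrm{Es}^\infty(n)\asymp n^{-\alpha},\qquad \mathrm{Es}(m,n)\asymp(m/n)^\alpha,\qquad \mathbf EM_n\asymp n^{2-\alpha}.\tag{2}$$

Thus $\beta=2-\alpha$.

**Theorem** (R. Masson [18, Corollary 4.5 and Proposition 4.6], in dimension three). *If $D\supset B(4r)$, then for every path $\eta$,*
$$\mathbf P(\gamma_D|_r=\eta)\asymp\mathbf P(\gamma_\infty|_r=\eta).\tag{3}$$
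*If $n\ge 8r$, then for all paths $\eta,\eta'$,*
$$\mathbf P\big(\gamma_n|_r=\eta,\ \gamma_n|^{4r}=\eta'\big)\le C\,\mathbf P(\gamma_n|_r=\eta)\,\mathbf P\big(\gamma_n|^{4r}=\eta'\big).\tag{4}$$

We also need two classical facts [10, Chapter 7].

- *Domain Markov property.* Given $\gamma_n|_r=\eta$, the rest of $\gamma_n$ is the loop-erasure of a walk from the last vertex of $\eta$, conditioned to leave $B(n)$ before returning to $\eta$ and stopped on leaving.
- *Reversibility.* For finite $D$, if $S[0,\tau_D]$ is reversed, loop-erased, and reversed again, the result has the law of $\gamma_D$.

### 2.2 The growth exponent

Our main result is

**Theorem 1.** *The growth exponent of LERW on $\mathbb Z^3$ satisfies $\beta<5/3$.*

It is deduced from a statement about the fluctuations of $X_n$.

**Theorem 2.** *There is $\delta>0$ such that, for all large $n$ and all $q\ge1$,*
$$\mathbf EX_n^q\ge n^{\delta(q-1)}(\mathbf EX_n)^q .$$

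**Corollary 3.**

1. *There is $\nu>3/5$ such that, almost surely, $\max_{k\le N}|\gamma_\infty(k)|\ge N^\nu$ for all large $N$.*
2. *The scaling limit of LERW on $\mathbb Z^3$ almost surely has Hausdorff dimension less than $5/3$.*
3. *The uniform spanning tree of $\mathbb Z^3$ has spectral dimension greater than $9/7$.*

### 2.3 Random walk estimates

Let $g_D$ be the Green's function of the walk killed on leaving $D$. For finite $A\subset D$, put
$$e_A^D(y)=\mathbf P_y\big(S(t)\notin A\text{ for }1\le t<\tau_D\big),\qquad \mathrm{cap}_D(A)=\sum_{y\in A}e_A^D(y).$$
We omit $D$ when $D=\mathbb Z^3$, and note that $\mathrm{cap}_D(A)\ge\mathrm{cap}(A)$. The following facts are standard [14]. Throughout, $a$ exceeds an absolute constant.

**(R1)** We have $g(x,y)\le C/(1+|x-y|)$. For $x,y\in B(z,a)$, we have $g_{B(z,2a)}(x,y)\ge c/a$.

**(R2)** The probability that a walk from $x$ hits $A$ before leaving $D$ is $\sum_{y\in A}g_D(x,y)e^D_A(y)$. If $A\cup\{x\}\subset B(z,a)$ and $D\supset B(z,2a)$, this is at least $c\,\mathrm{cap}_D(A)/a$. In particular, $\mathrm{cap}_D(B(z,a))\le Ca$.

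**(R3)** A walk started outside $B(2a)$ never enters $B(a)$ with probability at least $c$.

**(R4)** Let $O\subset\mathbb R^3$ be open and connected, $F\subset O$ compact, and $G\subset O$ an open ball. For all large $r$ and all $v\in\mathbb R^3$, a walk started in $v+rF$ reaches $v+rG$ before leaving $v+rO$ with probability at least $c(O,F,G)>0$.

## 3 Cages

### 3.1 Definition of a cage

**Definition 4.** A set $\Gamma\subset\mathbb Z^3$ is an *$\epsilon$-cage at scale $r$* if
$$\mathbf P_y\big(S[0,\tau_{10r}]\cap\Gamma=\emptyset\big)\le\epsilon\qquad\text{for all }y\in B(2r).$$
For $n\ge10r$, let $E_r(\epsilon)$ be the event that $\gamma_n|_{10r}$ is an $\epsilon$-cage at scale $r$.

The strong Markov property of $S'$ at time $\tau'_r$ shows that
$$X_{n,10r}\le\epsilon X_{n,r}\qquad\text{on }E_r(\epsilon).\tag{5}$$

### 3.2 The three estimates

Let $\mathcal F_r$ be the $\sigma$-field generated by $\gamma_n|_r$. The first estimate says that a cage can be built after any initial segment.

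**Proposition 5.** *For each $\epsilon>0$ there are $p=p(\epsilon)>0$ and $r_0=r_0(\epsilon)$ such that, whenever $r\ge r_0$ and $n\ge10r$,*
$$\mathbf P\big(E_r(\epsilon)\mid\mathcal F_r\big)\ge p .$$

The second limits what can be recovered on larger scales.

**Lemma 6.** *If $1\le r\le n/8$, then $\mathbf E[X_n\mid\mathcal F_r]\le C\,(r/n)^\alpha X_{n,r}$.*

The third is Lawler's third moment bound, in the form we need.

**Proposition 7.** *If $1\le r\le n/4$, then $\mathbf EX_{n,r}^3\le C/r$.*

These are proved in Sections 5, 6 and 7 respectively.

## 4 Estimate for $\mathbf EM_n$

We first derive the results of Section 2.2 from these three estimates.

*Proof of Theorem 2.* Put
$$Z=\frac{X_n}{\mathrm{Es}(n)},\qquad Z_r=\mathbf E[Z\mid\mathcal F_r],\qquad Y_r=r^\alpha X_{n,r}.$$
All these variables take finitely many values. By (2), (3) and Lemma 6, there are absolute constants $C_1,C_2$ such that
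$$\mathbf EY_r\le C_1,\qquad Z_r\le C_2Y_r\qquad(1\le r\le n/8).\tag{6}$$
Only now do we choose
$$\epsilon=(4\cdot10^\alpha C_1C_2)^{-1}.$$
Take the corresponding $p$ and $r_0\ge1$ from Proposition 5.

Suppose $r_0\le r\le n/80$, and let $A_r=\{Y_r\le2C_1Z_r\}\in\mathcal F_r$. By (6),
$$\mathbf E[Z_r;A_r^c]\le\frac{\mathbf EY_r}{2C_1}\le\frac12 .$$
Since $\mathbf EZ_r=1$, it follows that $\mathbf E[Z_r;A_r]\ge1/2$. On $A_r\cap E_r(\epsilon)$, (5) and (6) give
$$Z_{10r}\le C_2Y_{10r}\le C_210^\alpha\epsilon\,Y_r\le Z_r/2 .$$
Proposition 5 therefore implies
$$\mathbf E\big[Z_r;\ Z_{10r}\le Z_r/2\big]\ge p\,\mathbf E[Z_r;A_r]\ge p/2 .\tag{7}$$

Let $\phi(t)=t\log t$ and $\psi(t)=t\log t-t+1$, with $0\log0=0$. The function $\psi$ is non-negative and decreasing on $[0,1]$, is non-negative on $[1,\infty)$, and satisfies $\psi(1/2)>1/7$. For $a>0$ and $b\ge0$,
$$\phi(b)-\phi(a)-\phi'(a)(b-a)=a\,\psi(b/a).$$
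We have $\mathbf E[Z_{10r}\mid\mathcal F_r]=Z_r$, and $Z_{10r}=0$ on $\{Z_r=0\}$. Hence (7) yields
$$\mathbf E\phi(Z_{10r})-\mathbf E\phi(Z_r)=\mathbf E\big[Z_r\,\psi(Z_{10r}/Z_r);\ Z_r>0\big]\ge p/14 .$$

Sum this over $r=10^kr_0\le n/80$, $k\geq 0$. By Jensen's inequality, $\mathbf E\phi(Z_{r_0})\ge0$, and $\mathbf E\phi(Z)\ge\mathbf E\phi(Z_r)$ for every $r$. With $\delta=p/40$, we obtain for all large $n$
$$\mathbf E[Z\log Z]\ge\delta\log n .\tag{8}$$
A last application of Jensen's inequality, under the probability measure $Z\,d\mathbf P$, gives
$$\mathbf EZ^q\ge\exp\big((q-1)\,\mathbf E[Z\log Z]\big)\ge n^{\delta(q-1)}.\qquad\square$$

*Proof of Theorem 1.* By Theorem 2 with $q=3$ and Proposition 7, for large $n$,
$$n^{2\delta}\,\mathrm{Es}(n)^3\le\mathbf EX_n^3\le\mathbf EX_{n,n/4}^3\le C/n .$$
By (2), $\alpha\ge(1+2\delta)/3$. Hence $\beta\le5/3-2\delta/3$. $\square$

*Remark.* The bound on $\mathrm{Es}^\infty$ in (2) was used only for the first half of (6), and Theorem 1 does not depend on it. If $\alpha$ were equal to $1/3$, that half of (6) would follow from Proposition 7, and the argument above would give a contradiction.

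*Proof of Corollary 3.* Let $\sigma_r$ be the number of steps of $\gamma_\infty|_r$. By (3) and (2),
$$\mathbf E\sigma_r\le C\,\mathbf EM_{4r}\le Cr^\beta .$$
Fix $b\in(\beta,5/3)$. By Markov's inequality and the Borel–Cantelli lemma, almost surely $\sigma_{2^k}\le2^{kb}$ for all large $k$. This gives item 1 for any $\nu\in(3/5,1/b)$.

The dimension in item 2 equals $\beta$ [20], and the spectral dimension in item 3 equals $6/(3+\beta)$ [1]. Both items thus follow from Theorem 1. $\square$

## 5 The events $E_r$

### 5.1 Sketch of the proof of Proposition 5

We place a fine grid of congruent cells in a shell and make the underlying walk pass through them one at a time. In each cell, the loop-erasure acquires a piece whose capacity is comparable to the size of the cell. The later motion of the walk is kept away from that piece, so it is never erased.

The order of the constants matters. The capacity constant is absolute, because it is obtained inside a single cell. Refining the grid lowers the probability of the construction, but leaves this constant unchanged.

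### 5.2 Lower bound for the capacity in one cell

Let $\mathbf e_1=(1,0,0)$. For $z\in\mathbb R^3$ and $\ell>0$, the *cell* $\mathcal C=\mathcal C(z,\ell)$ is the open $\ell/4$-neighborhood of the segment $[z,z+\ell\mathbf e_1]$. Put
$$G=B(z,\ell/16),\qquad G'=B(z+\ell\mathbf e_1,\ell/16),\qquad U=B(z,\ell/4).$$
For a walk $S$ started in $G$, let $T$ be the first time it is in $G'$ or outside $\mathcal C$. We say that $S$ *traverses* the cell if $S(T)\in G'$. By (R4), for large $\ell$ this has probability at least an absolute constant $c_0$.

**Lemma 8.** *There are absolute constants $c_1>0$ and $\ell_0$ with the following property. Let $\ell\ge\ell_0$, let $K\subset\mathbb Z^3$ contain $U$, and let $\lambda$ be a finite path in $K$ ending at $x\in G$. Let $S$ start at $x$, and let $\Lambda$ be the longest initial segment of $\mathrm{LE}(\lambda\oplus S[0,T])$ contained in $K$. Then*
$$\mathbf P\big(S\text{ traverses }\mathcal C,\ \ \mathrm{cap}(\Lambda\cap\mathcal C)\ge c_1\ell\big)\ge c_1 .$$

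*Proof.* We adapt the argument of [17]. Let $\tilde S$ be an independent walk started at a uniformly chosen point of $G$, and let $\tilde T$ be its stopping time. By (R1),
$$\tilde g(v):=|G|^{-1}\sum_{y\in G}g(y,v)\le C/\ell\qquad\text{for all }v.\tag{9}$$

Let $I$ count the pairs $(a,b)$ such that
$$S(a)=\tilde S(b)\in G,\qquad S[0,a]\subset U,\qquad\tilde S[0,b]\subset U .$$
The lower bound in (R1) gives $\mathbf EI\ge c\ell^3\ell^{-2}=c\ell$. Considering the order in which each walk visits two given points, we also get
$$\mathbf EI^2\le\sum_{v,w\in G}\big(g(x,v)+g(x,w)\big)\big(\tilde g(v)+\tilde g(w)\big)g(v,w)^2\le\frac C\ell\sum_{v\in G}g(x,v)\sum_{w\in G}g(v,w)^2\le C\ell^2 .$$

For a pair $(a,b)$ counted by $I$, put $L=\mathrm{LE}(\lambda\oplus S[0,a])$. This path lies in $K$. Let $u$ be the least index with $L(u)\in S[a,T]$, and let $\tilde u$ be the least index with $L(\tilde u)\in\tilde S[b,\tilde T]$. Both exist, since the two continuations start at the last vertex of $L$. Call the pair *useful* if both walks traverse the cell and $\tilde u\le u$.

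Given $S[0,a]$ and $\tilde S[0,b]$, the two continuations are independent and identically distributed. By symmetry, the pair is useful with conditional probability at least $c_0^2/2$. So the number $I'\le I$ of useful pairs satisfies
$$\mathbf P(I'>0)\ge\frac{(\mathbf EI')^2}{\mathbf EI^2}\ge c_*$$
for an absolute constant $c_*>0$.

For a useful pair, (LE) shows that $L[0,u]$ is an initial segment of $\mathrm{LE}(\lambda\oplus S[0,T])$. It lies in $K$, so it is part of $\Lambda$. The vertex $L(\tilde u)$ thus belongs to $\Lambda$, and also to $\tilde S[b,\tilde T]\subset\mathcal C$. Consequently,
$$\mathbf P\big(S\text{ traverses }\mathcal C,\ \ \tilde S\text{ hits }\Lambda\cap\mathcal C\big)\ge c_* .$$

Given $S$, the probability that $\tilde S$ hits $\Lambda\cap\mathcal C$ is at most $C\,\mathrm{cap}(\Lambda\cap\mathcal C)/\ell$, by (R2) and (9). For any $\theta>0$, it follows that
$$\mathbf P\big(S\text{ traverses }\mathcal C,\ \ \mathrm{cap}(\Lambda\cap\mathcal C)\ge\theta\ell\big)\ge c_*-C\theta .$$
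Taking $\theta$ small proves the lemma. $\square$

### 5.3 A chain of cells

Fix $s\in(0,1/100)$. List the points of $4s\mathbb Z^3$ with $4\le|z|\le8$ as $z_1,\dots,z_J$, and put $z_j'=z_j+s\mathbf e_1$. Define
$$O_{2j-1}=\mathcal C(z_j,s),\qquad G_{2j-1}=\mathbb B(z_j,s/16),\qquad G_{2j}=\mathbb B(z_j',s/16).$$

**Lemma 9.** *There is an absolute constant $c_2\in(0,1)$ such that the following holds when $sr$ is large. If*
$$\mathrm{cap}(\Gamma\cap rO_{2j-1})\ge c_1sr\qquad\text{for }j=1,\dots,J,$$
*then $\Gamma$ is a $(1-c_2)^{1/(20s)}$-cage at scale $r$.*

*Proof.* Put $\ell=sr$ and $a_i=5r+20i\ell$, for integers $0\le i\le1/(20s)$. Start a walk in $B(2r)$, and let $v$ be its position at time $\tau_{a_i}$. Then $5r\le|v|<6r+1$.

Some $rz_j$ lies within distance $2\sqrt3\,\ell$ of $v$, so $rO_{2j-1}\subset\mathbb B(v,5\ell)$. By (R2), the walk hits $\Gamma$ before leaving $B(v,10\ell)$ with conditional probability at least an absolute constant $c_2$. This happens before it leaves $B(a_i+20\ell)\subset B(10r)$. Applying the strong Markov property at the successive times $\tau_{a_i}$ completes the proof. $\square$

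Next we connect the cells. Their closures are disjoint convex bodies in the shell $\{3<|z|<9\}$. We can therefore draw a simple polygonal arc across this shell, from the inner sphere to the outer one, which meets each closed cell exactly along its axis. We require it to visit the cells in the listed order, passing through each in the direction $\mathbf e_1$.

Outside the open cells, the arc consists of $J+1$ disjoint pieces, numbered $0,\dots,J$. Let $O_{2j}$ be the union of a thin open neighborhood of piece $j$ with the balls $\mathbb B(z_j',s/4)$ and $\mathbb B(z_{j+1},s/4)$. For $j=0$, replace the first ball by $\mathbb B(0,3)$. For $j=J$, replace the second by $\{|z|>9\}$.

If the neighborhoods are thin enough, the connected open sets $O_0,\dots,O_{2J}$ have these properties:

1. $O_i\cap O_k=\emptyset$ whenever $|i-k|\ge2$.
2. The closure of $G_i$ lies in $O_{i-1}\cap O_i$, for $1\le i\le2J$.
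3. $O_i$ is disjoint from $\mathbb B(0,3)$ for $i\ge1$, and is contained in $\mathbb B(0,9)$ for $i<2J$.

All of these sets depend only on $s$.

### 5.4 Proof of Proposition 5

Choose $s$ so that $(1-c_2)^{1/(20s)}\le\epsilon$, and let $r$ be large depending on $s$. Fix a possible value $\eta$ of $\gamma_n|_r$. It lies in $B(3r/2)$.

Let $S$ be a simple random walk from the last vertex of $\eta$, and put $H_a=\{S[1,\tau_a]\cap\eta=\emptyset\}$. By the domain Markov property, the conditional law of $\gamma_n$ is the law of
$$\eta\oplus\mathrm{LE}(S[0,\tau_n])\quad\text{given }H_n .$$

Let $t_0=\tau_{2r}$. For $1\le i\le2J$, let $t_i$ be the first time after $t_{i-1}$ at which $S$ is in $rG_i$. Put
$$K_j=\mathbb Z^3\cap r(O_0\cup\dots\cup O_{2j-2}),$$
and let $\Lambda_j$ be the longest initial segment of $\mathrm{LE}(S[0,t_{2j}])$ contained in $K_j$. Let $F$ be the event that $H_{2r}$ occurs, all the $t_i$ are finite, and:

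- (a) $S[t_0,t_1]\subset rO_0\setminus B(3r/2)$;
- (b) $S[t_i,t_{i+1}]\subset rO_i$ for $1\le i<2J$;
- (c) $\mathrm{cap}(\Lambda_j\cap rO_{2j-1})\ge c_1sr$ for $1\le j\le J$;
- (d) $S[t_{2J},\infty)\subset rO_{2J}$.

We bound the probability of $F$ one stage at a time, conditioning on the walk so far.

By (R4), requirement (a) and the even stages of (b) each have conditional probability at least $c(s)>0$. The same holds for (d): use (R4) to leave $B(20r)$, and then (R3) to stay outside $B(10r)$ forever.

At the odd stage $i=2j-1$, suppose the earlier requirements hold. Then $S[0,t_{2j-1}]\subset K_j$, and $K_j$ contains $B(rz_j,sr/4)$. Lemma 8 applies with $\ell=sr$. It shows that this stage of (b), together with the $j$-th condition in (c), has conditional probability at least $c_1$.

The number of stages depends only on $s$. So there is $p=p(s)>0$, independent of $\eta$, $r$ and $n$, such that
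$$\mathbf P(F)\ge p\,\mathbf P(H_{2r}).$$
On $F$ the walk never returns to $\eta$, by (a) and property 3. Thus $F\subset H_n\subset H_{2r}$, and $\mathbf P(F\mid H_n)\ge p$.

It remains to check that $F$ produces a cage. By property 3, $\tau_n>t_{2J}$. By property 1, the walk does not visit $K_j$ after time $t_{2j}$. Hence, by (LE), $\eta\oplus\Lambda_j$ is an initial segment of $\eta\oplus\mathrm{LE}(S[0,\tau_n])$. This segment lies in $B(9r)$, so it is part of $\gamma_n|_{10r}$. Condition (c) and Lemma 9 now show that $E_r(\epsilon)$ occurs. $\square$

## 6 Conditioning on an initial segment

*Proof of Lemma 6.* Given $\gamma_n$, let $h(y)$ be the probability that a walk from $y$, run until it leaves $B(n)$, avoids $\gamma_n|^{4r}$. This segment is disjoint from $B(4r)$, so $h$ is non-negative and harmonic there. By Harnack's inequality, $h\le Ch(0)$ on $B(2r)$.

Stopping $S'$ at time $\tau'_r$, we obtain
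$$X_n\le C\,X_{n,r}\,h(0).$$
The factor $X_{n,r}$ is $\mathcal F_r$-measurable, while $h(0)$ is a function of $\gamma_n|^{4r}$. By (4) and (2),
$$\mathbf E[h(0)\mid\mathcal F_r]\le C\,\mathbf Eh(0)=C\,\mathrm{Es}(4r,n)\le C(r/n)^\alpha.\qquad\square$$

## 7 The third moment of $X_{n,r}$

The counting idea in this section is Lawler's [9, 10, 11]. Of three walks avoiding a loop-erased path, one continues the walk that generated the path. The other two are joined into a single path, which meets the loop-erasure for the first time at their common starting point. Since $X_{n,r}$ involves only an initial segment, we give a localized version in full.

We may assume that $r$ is large. Put $\rho=r/6$ and
$$U=B(2\rho),\qquad V=B(4\rho),\qquad D=B(5r).$$
For $x\in B(\rho)$, we have $V\subset B(x,r)$ and $B(x,4r)\subset D$.

Let $\zeta$ be a self-avoiding path that starts outside $V$ and ends at $x\in U$. Its *head* is the initial segment ending at its last vertex outside $V$. The remaining vertices form its *tail*. Define
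$$e(\zeta)=e^U_{\mathrm{tail}(\zeta)\cap U}(x).$$
This is the probability that a walk from $x$ does not return to the tail before leaving $U$.

For $x\in B(\rho)$, run a walk from $x$ until it leaves $D$, reverse it, and let $\zeta^x$ be the loop-erasure of the reversed path. By reversibility, $\zeta^x$ read backwards is a LERW from $x$ to the exterior of $D$. Its segment up to the exit from $B(x,r)$ contains the tail of $\zeta^x$. Translation invariance and (3) therefore give
$$\mathbf EX_{n,r}^3\le C\,\mathbf E\,e(\zeta^x)^3\qquad\text{for every }x\in B(\rho).\tag{10}$$

An *excursion* in a finite set $W$ is a path $\omega[0,m]$, $m\ge2$, whose endpoints are outside $W$ and whose other vertices are in $W$. Let $\mu_W$ give it mass $6^{-m}$. If we mark a visit to $x$ and split the excursion there, the reversed past and the future become two independent walks from $x$, stopped on leaving $W$. Splitting at the first visit to a set $A\subset W$ shows that
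$$\mu_W(\omega\text{ visits }A)=\mathrm{cap}_W(A),\tag{11}$$
and that the path after this visit is a simple random walk.

Let $\omega$ be an excursion in $D$, and put $\zeta_t=\mathrm{LE}(\omega[0,t])$. A *sojourn* is a maximal time interval during which $\omega$ is in $U$. Call a time $t$ *good* if $\omega(t)\in B(\rho)$ and $\omega$ does not return to the tail of $\zeta_t$ during the rest of the sojourn containing $t$. Splitting $\omega$ at $t$ gives the identity
$$\sum_{x\in B(\rho)}\mathbf E\,e(\zeta^x)^3=\int\sum_{t\text{ good}}e(\zeta_t)^2\,d\mu_D(\omega).\tag{12}$$

Say that two good times $t,t'$ are *equivalent* if they lie in the same sojourn and $\zeta_t,\zeta_{t'}$ have the same head. Let $N_1$ be the number of sojourns during which $\omega$ visits $B(\rho)$. Let $N_2$ be the largest number of disjoint time intervals that begin with $\omega$ outside $V$ and end with $\omega$ in $U$. The next two lemmas hold for every $\omega$ and are proved in Section 8.

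**Lemma 10.** *The sum of $e(\zeta_t)^2$ over any one equivalence class is at most $C\rho$.*

**Lemma 11.** *There are at most $N_1N_2$ equivalence classes.*

*Proof of Proposition 7.* Both $N_1$ and $N_2$ vanish unless $\omega$ visits $U$. By (11) and (R2), this event has mass at most $C\rho$.

After the first visit to $U$, the path is a simple random walk. By (R3), $N_1$ and $N_2$ then have geometric tails, uniformly in $\rho$ and in the point of entry. Hence
$$\int N_1N_2\,d\mu_D\le C\rho .$$
By Lemmas 10 and 11, the right side of (12) is at most $C\rho^2$. Summing (10) over $x\in B(\rho)$ gives
$$\rho^3\,\mathbf EX_{n,r}^3\le C\rho^2.\qquad\square$$

## 8 Two combinatorial lemmas

Both proofs rest on one observation. Consider a step of $\omega$ within a sojourn. If it lands off the current head, the head does not change. If it lands on the head, the landing vertex is in $U$ and so precedes the last vertex of the head. The erasure is then cut back to the landing vertex, and the head becomes strictly shorter. In particular, the head never grows during a sojourn.

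### 8.1 Proof of Lemma 10

Let $t_1<\dots<t_k$ be an equivalence class, and put $x_i=\omega(t_i)$.

Suppose $i<j$. During $(t_i,t_j]$, the path $\omega$ avoids the head of $\zeta_{t_i}$, since otherwise the head would have shortened. It also avoids the tail, since $t_i$ is good. So $\zeta_{t_i}$ is an initial segment of $\zeta_{t_j}$, and $x_i$ is a vertex of the tail of $\zeta_{t_j}$ different from $x_j$. It follows that
$$e(\zeta_{t_j})\le e^U_{\{x_1,\dots,x_j\}}(x_j).$$

The square of the right side is the $\mu_U$-mass of the excursions that visit $x_j$ exactly once and avoid $x_1,\dots,x_{j-1}$. These sets of excursions are disjoint for different $j$, and every excursion in them visits $B(\rho)$. By (11) and (R2),
$$\sum_{j=1}^ke(\zeta_{t_j})^2\le\mathrm{cap}_U(B(\rho))\le C\rho.\qquad\square$$

### 8.2 Proof of Lemma 11

At most $N_1$ sojourns contain a good time. Fix one, and let $t_0$ be its first time.

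By the observation above, every head that occurs during this sojourn is an initial segment of $\zeta_{t_0}$. It ends at a vertex outside $V$, after which $\zeta_{t_0}$ stays in $V$ until it reaches $U$. Different heads thus give disjoint passages of $\zeta_{t_0}$ from the complement of $V$ to $U$.

Since $\zeta_{t_0}$ is a subsequence of $\omega$, there are at most $N_2$ such passages. Each sojourn therefore contains at most $N_2$ classes. $\square$
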